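\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools,bm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\kn}{\mathfrak{n}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kp}{\mathfrak{p}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\kd}{\mathfrak{d}}
\newcommand{\kC}{\mathfrak{C}}
\newcommand{\F}{\mathfrak{F}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mL}{\mathcal{L}}
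\newcommand{\mO}{\mathcal{O}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Res}{\operatorname{Res}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\renewcommand{\bar}{\overline}

\title{Large sieves for sparse families on $\mathrm{GL}_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mS$ be any set of unitary cuspidal automorphic representations of $\GL_n$ over a number field, each of analytic conductor at most $Q$. Up to a factor $(NQ)^{o(1)}$, Pascadi and Thorner bounded the large sieve constant of $\mS$ for sums of length $N$ by $N+Q^n|\mS|$. We save a power of $|\mS|$, with no unproved hypothesis and uniformly over Rankin--Selberg twists. Up to the same factor, we prove:
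\begin{enumerate}
\item for $n\ge4$, the bound $N+|\mS|^2+Q^{n+2}|\mS|^{1/2}$, in which the term $|\mS|^2$ is optimal when $n\ge 8$;
\item for $n\ge4$ and $|\mS|\ge Q^{2(n+2)/3}$, the bound $N+N^{1/2}|\mS|$, which is the one that duality gives under the generalized Lindel\"of hypothesis;
\item for every $n$, the bound $N+Q^n|\mS|^{3/4}$ when $|\mS|\le Q^{n/2}$, and some power saving whenever $Q^{\delta}\le|\mS|\le Q^{n-\delta}$.
\end{enumerate}
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

\subsection{Large sieve inequalities}

For primitive Dirichlet characters, the large sieve \cite[Theorem 7.13]{IK} gives
\[
\sum_{q\le Q}\ \sideset{}{^*}\sum_{\chi \bmod q}\Big|\sum_{m\le N}a_m\chi(m)\Big|^2\le (N+Q^2)\sum_{m\le N}|a_m|^2 .
\]
We study the same question for an arbitrary set of cusp forms on $\GL_n$, which may be far too thin or irregular for a trace formula to isolate.

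We use the notation of Pascadi and Thorner \cite{PT}. Let $F$ be a number field, and write $\N\kn$ for the norm of a nonzero ideal $\kn\subseteq\mO_F$. Let $\F_n$ be the set of cuspidal automorphic representations of $\GL_n(\A_F)$ whose central character is unitary and trivial on the positive reals. Write $\kC_\pi$ for the analytic conductor, $\F_n(Q)=\{\pi\in\F_n:\kC_\pi\le Q\}$, and $\lambda_\pi(\kn)$, $\lambda_{\pi\times\pi_0}(\kn)$ for the Dirichlet coefficients of $L(s,\pi)$, $L(s,\pi\times\pi_0)$. For a finite set $\mS\subseteq\F_n$ and $\pi_0\in\F_{n_0}$, let $C(N,\mS,\pi_0)$ be the least constant such that
\[
\sum_{\pi\in\mS}\Big|\sum_{\N\kn\le N}a(\kn)\lambda_{\pi\times\pi_0}(\kn)\Big|^2\le C(N,\mS,\pi_0)\sum_{\N\kn\le N}|a(\kn)|^2\lambda_{\pi_0\times\tilde\pi_0}(\kn)
\]
for all complex numbers $a(\kn)$. When $\pi_0$ is trivial, this is the large sieve constant $C(N,\mS)$ for the coefficients $\lambda_\pi(\kn)$. Put $Q=\max_{\pi\in\mS}\kC_\pi$.

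Up to a factor $(NQ)^{o(1)}$, the work of Duke and Kowalski \cite{DK} bounds $C(N,\mS)$ by $N+N^{1/2}Q^{n/2}|\mS|$ under the generalized Ramanujan conjecture (GRC). Thorner and Zaman \cite{TZ} and Humphries and Thorner \cite{HT} found unconditional bounds whose strength depends on progress towards GRC. The best result that we know for general $\mS$ is \cite[Theorem 1.1]{PT}:
\begin{equation}\label{eq:PT}
C(N,\mS,\pi_0)\ll_{n,[F:\Q]}(NQ)^{o(1)}(N+Q^n|\mS|).
\end{equation}
All of these rest on duality and the convexity bound for $L(s,\pi\times\tilde\pi')$. With the generalized Lindel\"of hypothesis (GLH) in place of convexity, the same argument gives
\begin{equation}\label{eq:GLH}
C(N,\mS,\pi_0)\ll (NQ)^{o(1)}(N+N^{1/2}|\mS|)\ll (NQ)^{o(1)}(N+|\mS|^2).
\end{equation}
The ideal bound $N+|\mS|$ fails for some families; see \cite{IL,dFDH}. Our main result reduces the exponent of $|\mS|$ in \eqref{eq:PT} from $1$ to $\frac12$, at the cost of a factor $Q^2$, until the conditional bound \eqref{eq:GLH} is reached.

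\begin{theorem}\label{thm:main}
Let $n\ge4$. If $\mS\subseteq\F_n(Q)$, $\pi_0\in\F_{n_0}$, and $N\ge1$, then
\begin{align}
C(N,\mS,\pi_0)&\ll_{n,F}(NQ)^{o(1)}\big(N+|\mS|^2+Q^{n+2}|\mS|^{1/2}\big),\label{eq:main1}\\
C(N,\mS,\pi_0)&\ll_{n,F}(NQ)^{o(1)}\big(N+N^{1/2}|\mS|+N^{1/2}Q^{2(n+2)/3}\big).\label{eq:main2}
\end{align}
In particular, \eqref{eq:GLH} holds unconditionally, for every $N$, when $|\mS|\ge Q^{2(n+2)/3}$.
\end{theorem}

The bound \eqref{eq:main1} is stronger than \eqref{eq:PT} when $Q^4<|\mS|<Q^n$. The next result has a weaker exponent, but it loses no power of $Q$ and holds in every rank. It improves \eqref{eq:PT} throughout the range $Q^\delta\le|\mS|\le Q^{n-\delta}$, for any fixed $\delta>0$.

\begin{theorem}\label{thm:small}
Let $n\ge1$ and $k\ge2$ be integers. If $\mS\subseteq\F_n(Q)$, $|\mS|\le (Q^{n})^{1-1/k}$, $\pi_0\in\F_{n_0}$, and $N\ge1$, then
\[
C(N,\mS,\pi_0)\ll_{k,n,[F:\Q]}(NQ)^{o(1)}\big(N+Q^n|\mS|^{1-\frac1{2k}}\big).
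\]
In both the hypothesis and the conclusion, $Q^n$ may be replaced with $\max_{\pi,\pi'\in\mS}\kC_{\pi\times\tilde\pi'}^{1/2}$.
\end{theorem}

The table shows how large $N$ must be for each result to give the sharp bound $N(NQ)^{o(1)}$.

\begin{center}\small
\begin{tabular}{c|c|c|c|c}
\cite{DK} (GRC)&\cite{PT}&Theorem \ref{thm:small} ($|\mS|\le Q^{n/2}$)&Theorem \ref{thm:main}&GLH\\ \hline
$Q^n|\mS|^2$&$Q^n|\mS|$&$Q^n|\mS|^{3/4}$&$Q^{n+2}|\mS|^{1/2}+|\mS|^2$&$|\mS|^2$
\end{tabular}
\end{center}

\begin{remark}
Like \eqref{eq:PT}, both theorems remain true for the coefficients of $L(s,\pi\times\pi_0)^{-1}$ and $\log L(s,\pi\times\pi_0)$; see \eqref{eq:duality}. Stronger bounds are known in certain ranges for complete spectral families \cite{Bl23,Jana,Young}. For very small families, uniform subconvexity also does better where it is available, as it is for $n=1$.
\end{remark}

\subsection{Optimality}

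The range $N\ge|\mS|^2$ cannot be enlarged in a bound that is uniform in $\pi_0$.

\begin{theorem}\label{thm:lower}
Let $F=\Q$, $n\ge2$, and $0<\delta\le1$. There is a sequence of triples $(N,\mS,\pi_0)$, with $\mS\subseteq\F_n(Q)$, $\pi_0\in\F_{n+1}$, and $Q\to\infty$, such that
\[
|\mS|=Q^{n-1+o(1)},\qquad N=|\mS|^{2-\delta+o(1)},\qquad C(N,\mS,\pi_0)\ge N|\mS|^{\delta/n-o(1)} .
\]
\end{theorem}

When $n\ge8$, the term $|\mS|^2$ exceeds $Q^{n+2}|\mS|^{1/2}$ by a power of $Q$ for these families. It therefore cannot be replaced in \eqref{eq:main1} by a smaller power of $|\mS|$.

\begin{remark}
One would like \eqref{eq:GLH} for every $\mS$. We do not prove this: the case $|\mS|<Q^{2(n+2)/3}$ remains open.
\end{remark}

\subsection{Short sums}

In \cite[Corollary 1.2]{PT}, the next bound is proved with an $\ell^\infty$ norm of the coefficients $a(\kn)$ in place of the $\ell^2$ norm. One of our lemmas removes this restriction.

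\begin{theorem}\label{thm:short}
If $\mS\subseteq\F_n(Q)$, $\pi_0\in\F_{n_0}$, $N\ge1$, and $k\ge1$ is an integer, then
\[
C(N,\mS,\pi_0)\ll_{k,n,[F:\Q]}(NQ)^{o(1)}\big(N|\mS|^{1-1/k}+Q^{n/k}|\mS|\big).
\]
\end{theorem}

\subsection*{Analytic notation}
We may assume that $Q$ is large. We write $f\lesssim g$ if $f\ll_\eps Q^\eps g$ for every $\eps>0$, and call a quantity \emph{negligible} if it is $O_A(Q^{-A})$ for every $A$. Implied constants may depend on $n$, $[F:\Q]$, $k$, and $\eps$. From Section \ref{sec:classes} onwards they may also depend on $F$ and on a parameter $\eta$, which is fixed before $\eps$. The constants in exponents $O(\eps)$ and $O(\eta)$ are independent of $\eps$ and $\eta$.

\subsection*{Structure of paper}
Section \ref{sec:outline} describes the method, and Section \ref{sec:L} collects facts about $L$-functions. Theorems \ref{thm:short} and \ref{thm:small} are proved in Sections \ref{sec:gram} and \ref{sec:small}. Sections \ref{sec:classes} and \ref{sec:local} prepare for the proof of Theorem \ref{thm:main} in Section \ref{sec:main}. Section \ref{sec:lower} proves Theorem \ref{thm:lower}.

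\section{Informal outline}\label{sec:outline}

In this section only, we ignore factors $Q^{o(1)}$ and write $K=|\mS|$ and $R=Q^{2n}$.

\subsection{Previous work on $\GL_n$ large sieves}
Pascadi and Thorner bound $C(N,\mS,\pi_0)$ by the operator norm $\Delta(N)$ of the positive semi-definite matrix
\[
G(N)=\Big(\sum_{\N\kn\le N}\lambda_{\pi\times\tilde\pi'}(\kn)\Big)_{\pi,\pi'\in\mS}.
\]
After smoothing, $G(N)$ is a diagonal matrix of size $N$ plus an error matrix $\mE(N)$. Bounding each entry of $\mE(N)$ by $R^{1/2}$ gives \eqref{eq:PT}. We do not improve the bound for any single entry. We estimate instead $B=\sup_N N^{-1/2}\|\mE(N)\|$, which GLH would bound by $K$.

\subsection{The new ideas}

\subsubsection{Reflection and powers}
The functional equation expresses $\mE(N)$ through $G(R/N)$ and root numbers. H\"older's inequality then lengthens the short dual sum. For Dirichlet polynomials this combination is due to Jutila \cite{Jut} and Heath-Brown \cite{HB}. On $\GL_n$, multiplying coefficients without GRC is a difficulty; see \cite[Section 2.2.4]{PT}. We avoid it by working with all the Schur polynomials in the local parameters, which entered this subject in \cite{TZ}. They span an algebra, and we obtain $\Delta(M)^k\le K^{k-1}\Delta(M^k)$. The Hilbert--Schmidt norm does not see root numbers, and using it leads to Theorem \ref{thm:small}.

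Archimedean parameters with real part above $\frac14$ obstruct the contour shift in this argument. They also produce trivial zeros, as in \cite{LRS,LP}. We use these zeros to prove a weighted large sieve of the kind proposed at the end of \cite[Section 1.5]{PT}, which absorbs the loss.

\subsubsection{Classes}
To keep the operator norm we must separate $\pi$ from $\pi'$ in the functional equation, as Young \cite{Young} does for $\mathrm{SL}_3(\Z)$. We divide $\F_n(Q)$ into about $Q^2$ classes, on each of which the ramified and archimedean components are nearly constant. The variables then separate on every pair of classes.

\subsubsection{Mass in the cusp}
Even on one class, these arguments give only $B\le K+R^{1/4}K^{1/2}$. To go further we use the Rankin--Selberg integral. For a unit vector $\Phi=\sum_\pi b_\pi\phi_\pi$, the quadratic form attached to the matrix of central values is $\int|\Phi|^2E(g,\frac12)$, up to local factors. We bound the Eisenstein series pointwise and unfold again, an approach that Blomer \cite{Bl12} took for a single form in a second moment problem.

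At height $h$ in the cusp, $E(g,\frac12)$ has size at most $h^{1/2}$. The mass of $\Phi$ above this height is controlled by $\Delta(M)$ for a short length $M$, where H\"older's inequality applies. The mass is also at most $1$. Taking the better estimate at each height gives
\[
B\le R^{1/4}K^{1/4}+(KB)^{1/2},
\]
and hence $B\le K+R^{1/4}K^{1/4}$. The local factors occur on both sides of this argument and cancel in the second term, so we never need to evaluate them. We choose the local vectors by prescribing them in the Kirillov model, following Jana and Nelson \cite{JN}.

\section{Properties of \texorpdfstring{$L$}{L}-functions}\label{sec:L}

\subsection{Local components}
At each place $v$, fix representatives $\delta$ for the unitary discrete series of the groups $\GL_m(F_v)$ modulo twists by $|\det|^{it}$. For $v\mid\infty$, take those with central character trivial on $\R_{>0}$. For finite $v$, fix representatives $\rho$ for the unitary supercuspidals, including the trivial character, and take the generalized Steinberg representations $\St_\ell(\rho)$. For $\pi\in\F_n$ we have, by \cite{LRS,MS},
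\begin{equation}\label{eq:local}
\pi_v\cong\mathop{\boxplus}_i\,\delta_i|\det|^{-z_i},\qquad \theta_v(\pi):=\max_i\re z_i\le\frac12-\frac1{n^2+1}.
\end{equation}
At $v=\kp$ we take $0\le\im z_i<2\pi/\log\N\kp$. By unitarity, replacing every $z_i$ with $-\bar z_i$ permutes the constituents. We write $\kC(\cdot)$ for local analytic conductors.

Let $v=\kp$ and $\delta_i=\St_{\ell_i}(\rho_i)$. For a pair $\iota=(\rho,\ell)$, let $e_\iota$ be the number of unramified twists fixing $\rho$, which is at most the degree of $\rho$. Define the multiset
\[
X_\iota(\pi)=\{\N\kp^{e_\iota(z_i-(\ell_i-\ell)/2)}:\rho_i=\rho,\ \ell_i\ge\ell\}.
\]
Then $\sum_\iota|X_\iota(\pi)|\le n$, and by \cite{JPSS} (see also \cite[Appendix A]{ST}),
\begin{equation}\label{eq:euler}
L(s,\pi_\kp\times\tilde\pi'_\kp)=\prod_\iota\ \prod_{x\in X_\iota(\pi)}\ \prod_{x'\in X_\iota(\pi')}\big(1-x\bar{x'}\,\N\kp^{-e_\iota s}\big)^{-1}.
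\end{equation}

For $v\mid\infty$, we have $L(s,\pi_v\times\tilde\pi_v')=\prod_{i,j}L(s-z_i-\bar{z_j'},\delta_i\times\tilde\delta_j')$. The function $L(s,\delta\times\tilde\delta')$ has a pole at $0$ exactly when $\delta=\delta'$, and its other poles lie in $(-\infty,-\frac12]$. Hence the poles of $L(s,\pi_v\times\tilde\pi_v')$ in $\re s>\frac12$ are the points of that half-plane of the form
\begin{equation}\label{eq:trivial}
s=z_i+\bar{z_j'}\qquad\text{with }\delta_i=\delta_j'.
\end{equation}
Each of them is a trivial zero of $L(s,\pi\times\tilde\pi')$.

\subsection{Rankin--Selberg $L$-functions}
The following facts are recalled in \cite[Section 3]{PT}. Let $\pi,\pi'\in\F_n(Q)$. Then $\kC_{\pi\times\tilde\pi'}\ll Q^{2n}$. The function $L(s,\pi\times\tilde\pi')$ is entire, except for a simple pole at $s=1$ with residue $\lesssim1$ when $\pi=\pi'$. On $\re s=-A\le0$ it is $\ll_A\kC_{\pi\times\tilde\pi'}^{1/2+A+\eps}(1+|s|)^{O_A(1)}$. It satisfies $L(s,\pi\times\tilde\pi')=\gamma_{\pi,\pi'}(s)L(1-s,\tilde\pi\times\pi')$, where
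\begin{equation}\label{eq:gamma}
\gamma_{\pi,\pi'}(s)=W(\pi\times\tilde\pi')\,(D_F^{n^2}\N\kq_{\pi\times\tilde\pi'})^{\frac12-s}\prod_{v\mid\infty}\prod_{i,j}\frac{L(1-s+z_i+\bar{z_j'},\tilde\delta_i\times\delta_j')}{L(s-z_i-\bar{z_j'},\delta_i\times\tilde\delta_j')}.
\end{equation}
Here $D_F$ is the absolute discriminant, $\kq_{\pi\times\tilde\pi'}$ is the arithmetic conductor, and $|W(\pi\times\tilde\pi')|=1$.

We have $|\F_n(Q)|\ll_F Q^{2n+1}$ by \cite[Theorem A.1]{BTZ}. So in proving Theorems \ref{thm:main}--\ref{thm:lower} we may assume that $|\mS|\le Q^{O(1)}$.

\section{Gram matrices of Rankin--Selberg coefficients}\label{sec:gram}

\subsection{Duality and smoothing}
We write $V\succeq V'$ if $V-V'$ is positive semi-definite, $\circ$ for the entrywise product, $\|\cdot\|=\|\cdot\|_\infty$ for the operator norm, and $\|\cdot\|_2$ for the Hilbert--Schmidt norm. Throughout, $r\in\{2,\infty\}$. Both norms increase along the positive semi-definite cone, and this cone is closed under $\circ$. We also use the standard inequalities
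\begin{equation}\label{eq:schur}
\|V\circ P\|\le\|V\|\max_iP_{ii}\quad(P\succeq0),\qquad \|V\circ P\|\ge\|V\|\min_i|y_i|^2\quad(V\succeq0,\ P\succeq yy^*).
\end{equation}

For $T\subseteq\mS$, define the $T\times T$ matrices
\[
H(\kn)=(\lambda_{\pi\times\tilde\pi'}(\kn)),\qquad G_T(N)=\sum_{\N\kn\le N}H(\kn),\qquad \mL(s)=(L(s,\pi\times\tilde\pi')),\qquad \mR=\Res_{s=1}\mL(s),
\]
and put $\Delta_T(N)=\|G_T(N)\|$. By \cite[Proposition 4.7]{PT}, we have $H(\kn)\succeq0$ and
\[
\Big|\sum_\pi b_\pi\lambda_{\pi\times\pi_0}(\kn)\Big|^2\le\lambda_{\pi_0\times\tilde\pi_0}(\kn)\sum_{\pi,\pi'}b_\pi\bar{b_{\pi'}}\lambda_{\pi\times\tilde\pi'}(\kn)
\]
for every vector $b$. The same holds with the coefficients of $L^{-1}$ or $\log L$ on the left. By duality,
\begin{equation}\label{eq:duality}
C(N,\mS,\pi_0)\le\Delta_\mS(N).
\end{equation}

Fix a smooth $w\colon(0,\infty)\to[0,1]$, supported in $[\frac14,4]$ and equal to $1$ on $[\frac12,2]$, with Mellin transform $\hat w$. For $N>0$, define $\mE_T(N)$ by
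\[
G_T^w(N):=\sum_\kn H(\kn)w(\N\kn/N)=\hat w(1)N\mR+\mE_T(N).
\]
Then $\mE_T(N)$ is the inverse Mellin transform of $\hat w(s)\mL(s)$ along any line to the left of $1$. Thus
\begin{gather}
\int_0^\infty\mE_T(N)N^{-s}\frac{dN}N=\hat w(s)\mL(s)\qquad(\re s<1),\label{eq:mellin}\\
\mE_T(N)_{\pi,\pi'}\ll_A Q^{n+\eps}(Q^{2n}/N)^A\qquad(A\ge0).\label{eq:entries}
\end{gather}
Put
\[
B_r(T)=1+\sup_{N>0}N^{-1/2}\|\mE_T(N)\|_r,\qquad B(T)=B_\infty(T).
\]
These numbers are at most $|T|Q^{O(1)}$. Since $G_T(N)\preceq\sum_{1\le2^i\le N}G_T^w(N/2^i)$, we have
\begin{equation}\label{eq:basic}
\|G_T(N)\|_r\lesssim|T|^{1/r}N+\sum_{1\le2^i\le N}\|\mE_T(N/2^i)\|_r\ll|T|^{1/r}N+B_r(T)N^{1/2}.
\end{equation}

\subsection{Products}

\begin{lemma}\label{lem:product}
For all $\km,\kn$ we have $H(\km)\circ H(\kn)\preceq c_\eps\N(\km\kn)^\eps H(\km\kn)$, where $c_\eps$ depends only on $n$, $[F:\Q]$, and $\eps$.
\end{lemma}

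\begin{proof}
If $\km$ and $\kn$ are coprime, then $H(\km)\circ H(\kn)=H(\km\kn)$. By the divisor bound, it suffices to show that
\[
H(\kp^a)\circ H(\kp^{a'})\preceq(a+a'+1)^{O(1)}H(\kp^{a+a'}).
\]
Consider tuples of partitions $\bm\mu=(\mu_\iota)_\iota$ with at most $n$ nonzero parts in total. Put $|\bm\mu|=\sum e_\iota|\mu_\iota|$ and $s_{\bm\mu}(\pi)=\prod_\iota s_{\mu_\iota}(X_\iota(\pi))$, a product of Schur polynomials. For a tuple with more than $n$ parts this product vanishes. By \eqref{eq:euler} and Cauchy's identity,
\begin{equation}\label{eq:cauchy}
H(\kp^a)=\sum_{|\bm\mu|=a}s_{\bm\mu}s_{\bm\mu}^*.
\end{equation}
For $|\bm\alpha|=a$ and $|\bm\beta|=a'$, the Littlewood--Richardson rule gives $s_{\bm\alpha}s_{\bm\beta}=\sum_{|\bm\mu|=a+a'}c^{\bm\mu}_{\bm\alpha\bm\beta}s_{\bm\mu}$. The coefficients count tableaux with at most $n$ rows in total and entries at most $n$, so they are at most $(a+a'+1)^{n^2}$.

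If $c^{\bm\mu}_{\bm\alpha\bm\beta}\ne0$, then $\bm\alpha$ and $\bm\beta$ are contained in $\bm\mu$, and $\mu_\iota$ is empty whenever $\alpha_\iota$ and $\beta_\iota$ both are. Hence the sum of the coefficients over $\bm\mu$, and their sum over $(\bm\alpha,\bm\beta)$, are each at most $(a+a'+1)^{O(1)}$. By Cauchy--Schwarz, every $b\in\CC^T$ satisfies
\[
\sum_{\bm\alpha,\bm\beta}|\langle s_{\bm\alpha}s_{\bm\beta},b\rangle|^2\le(a+a'+1)^{O(1)}\sum_{\bm\mu}|\langle s_{\bm\mu},b\rangle|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:holder}
For $M\ge1$ and an integer $k\ge1$, we have $\|G_T(M)\|_r^k\ll M^\eps|T|^{k-1}\|G_T(M^k)\|_r$.
\end{lemma}

\begin{proof}
Let $G=G_T(M)$. Lemma \ref{lem:product} and the divisor bound give $\|G^{\circ k}\|_r\ll M^\eps\|G_T(M^k)\|_r$. It remains to see that $\|G\|_r^k\le|T|^{k-1}\|G^{\circ k}\|_r$. For $r=2$ this is H\"older's inequality. For $r=\infty$, write $G$ as the Gram matrix of vectors $x_\pi$, and choose a unit vector $u$ with $\|G\|=\sum_\pi|\langle x_\pi,u\rangle|^2$. Then
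\[
\|G\|^k\le|T|^{k-1}\sum_\pi|\langle x_\pi^{\otimes k},u^{\otimes k}\rangle|^2\le|T|^{k-1}\|G^{\circ k}\|.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:short}]
By \eqref{eq:entries} with $A=0$ and \eqref{eq:basic}, we have $\Delta_\mS(N^k)\ll(NQ)^\eps(N^k+Q^n|\mS|)$. Now apply Lemma \ref{lem:holder} and \eqref{eq:duality}.
\end{proof}

\subsection{Weights for non-tempered archimedean components}

\begin{definition}
A pair $(T,a)$ is \emph{admissible} if $a=\frac14$, or if there exist $v\mid\infty$, a representative $\delta$, and $z\in\CC$ with $\re z=a>\frac14$, such that each $\pi\in T$ has a constituent $\delta|\det|^{-z_\pi}$ at $v$ with $|z_\pi-z|\le1/\log Q$. We put
\[
U_r(T,a;X)=\sup_{1\le M\le X}(X/M)^{2a}\|G_T(M)\|_r,
\]
with the value $0$ when $X<1$.
\end{definition}

Since $a\ge\frac14$, the function $X^{-1/2}U_r(T,a;X)$ is nondecreasing.

\begin{lemma}\label{lem:weighted}
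If $(T,a)$ is admissible, $k\ge1$, and $X\le Q^{O(1)}$, then
\[
U_r(T,a;X)\lesssim|T|^{1-\frac1k}\big(|T|^{\frac1{rk}}X+B_r(T)^{\frac1k}X^{\frac12}\big).
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:holder} gives $U_r(T,a;X)^k\lesssim|T|^{k-1}U_r(T,a;X^k)$, so we may take $k=1$ and $X\ge1$. If $a\le\frac14+1/\log Q$, the claim follows from \eqref{eq:basic}. Otherwise $\re z_\pi>\frac14$ for all $\pi\in T$.

Put $D_y=\diag(y^{z_\pi})$. By \eqref{eq:mellin}, the $(\pi,\pi')$ entry of $\int_0^\infty D_y\mE_T(X/y)D_y^*\,dy/y$ is the value of $X^s\hat w(s)L(s,\pi\times\tilde\pi')$ at $s=z_\pi+\bar{z_{\pi'}}$. This vanishes by \eqref{eq:trivial}. Therefore
\[
I:=\int_1^\infty D_yG^w_T(X/y)D_y^*\frac{dy}y=\hat w(1)X\int_1^\infty D_y\mR D_y^*\frac{dy}{y^2}-\int_0^1D_y\mE_T(X/y)D_y^*\frac{dy}y.
\]
The first integral on the right converges uniformly, by \eqref{eq:local}. In the second, $\|D_y\|^2\le y^{1/2}$, and the range $y<Q^{-3n}$ is negligible by \eqref{eq:entries}. Thus $\|I\|_r\lesssim|T|^{1/r}X+B_r(T)X^{1/2}$.

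Let $1\le M\le X$, $Y=X/M$, and $V=\sum_{M/2<\N\kn\le M}H(\kn)$. Restricting the definition of $I$ to $Y\le y\le2Y$ gives
\[
I\succeq D_Y\Big(\int_1^2D_yVD_y^*\frac{dy}y\Big)D_Y^*.
\]
Here $D_y=y^z(1+O(1/\log Q))$ and $\|D_Y^{-1}\|\ll Y^{-a}$. Hence $Y^{2a}\|V\|_r\ll\|I\|_r$. Summing over $M,M/2,\ldots$ finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:small}}\label{sec:small}

\subsection{Reflection}\label{sec:reflection}
Let $R$ satisfy $\kC_{\pi\times\tilde\pi'}\ll R\ll Q^{2n}$ for all $\pi,\pi'\in\mS$. Let $N\ge1$ and $X=Q^\eps R/N$. We say that $(\pi,\pi')$ \emph{allows} $\beta\in[0,1]$ if $L(s,\pi_\infty\times\tilde\pi'_\infty)$ has no pole with $\re s>\beta$ and $|\im s|\le2Q^\eps$.

Write $\mE_\mS(N)_{\pi,\pi'}$ as an integral over $\re s=-1$, apply the functional equation, and expand the dual Dirichlet series. The terms with $\N\kn>X$ are negligible, as we see by moving the contour far to the left. For the other terms, the decay of $\hat w$ lets us truncate at $|\im s|\le Q^\eps$ and then move the contour to the right. If $(\pi,\pi')$ allows $\beta$, then up to a negligible error
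\begin{equation}\label{eq:reflect}
\mE_\mS(N)_{\pi,\pi'}=\sum_{\substack{M=X/2^i\\ 1\le M\le X}}\frac1{2\pi i}\int_{\substack{\re s=1-\beta-\eps\\|\im s|\le Q^\eps}}\hat w(s)N^s\gamma_{\pi,\pi'}(s)(V_{M,s})_{\pi,\pi'}\,ds,
\end{equation}
where $V_{M,s}=\sum_{M/2<\N\kn\le M}\bar{H(\kn)}\,\N\kn^{s-1}$. On this contour, Stirling's formula gives
\begin{equation}\label{eq:stirling}
\gamma_{\pi,\pi'}(s)\ll Q^{O(\eps)}\kC_{\pi\times\tilde\pi'}^{\beta-1/2}.
\end{equation}
Write each $\bar{H(\kn)}$ as a Gram matrix. H\"older's inequality for Schatten norms then bounds the $T\times T'$ block of $V_{M,s}$:
\begin{equation}\label{eq:block}
\|(V_{M,s})_{T\times T'}\|_r\ll M^{-\beta}\|G_T(M)\|_r^{1/2}\|G_{T'}(M)\|_r^{1/2}.
\end{equation}
If $(T,a)$ and $(T',a')$ are admissible and $\beta=a+a'+\eps$, it follows that
\begin{equation}\label{eq:block2}
|N^s|R^{\beta-\frac12}\|(V_{M,s})_{T\times T'}\|_r\ll Q^{O(\eps)}NR^{-\frac12}U_r(T,a;X)^{\frac12}U_r(T',a';X)^{\frac12}.
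\end{equation}

\subsection{The Hilbert--Schmidt norm}
Let $K=|\mS|$. Take $v\mid\infty$, a representative $\delta$, and $z\in(\log Q)^{-1}\Z[i]$. To this triple attach the set $T$ of $\pi\in\mS$ having a constituent $\delta|\det|^{-z_\pi}$ at $v$ with $|z_\pi-z|\le1/\log Q$, and the number $a=\max(\frac14,\re z)$. These pairs $(T,a)$ are admissible, and $\sum|T|\ll K$.

Call two such pairs \emph{linked} if they have the same $v$ and $\delta$, and their values of $z$ differ by at most $3Q^\eps$. Each is linked to $O(Q^{3\eps})$ others. By \eqref{eq:trivial}, any $(\pi,\pi')$ either allows $\frac12+\eps$, or lies in $T\times T'$ and allows $a+a'+\eps$ for some linked pairs $(T,a)$, $(T',a')$. Indeed, we may use the rightmost pole with $|\im s|\le2Q^\eps$.

Apply \eqref{eq:reflect} and \eqref{eq:stirling} to each entry with its own $\beta$. Then \eqref{eq:block2} and Minkowski's inequality give
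\[
\|\mE_\mS(N)\|_2^2\ll 1+Q^{O(\eps)}N^2R^{-1}\Big(U_2(\mS,\tfrac14;X)^2+\sum_{(T,a)}U_2(T,a;X)^2\Big).
\]
We insert Lemma \ref{lem:weighted} with $k\ge2$. After squaring, every power of $|T|$ has exponent at least $1$, and $B_2(T)\le B_2:=B_2(\mS)$. Hence
\begin{equation}\label{eq:HS}
\|\mE_\mS(N)\|_2\lesssim R^{\frac12}K^{1-\frac1{2k}}+N^{\frac12}K^{1-\frac1k}B_2^{\frac1k}.
\end{equation}
For $N\le R^{1/2}$, Lemma \ref{lem:weighted} with $k=2$ also gives
\[
\|\mE_\mS(N)\|_2\lesssim K^{1/2}N+\|G_\mS(4N)\|_2\lesssim K^{3/4}N+(KB_2N)^{1/2}.
\]
For $N>R^{1/2}$ we use \eqref{eq:HS} with $k=2$. Together these yield $B_2\lesssim R^{1/4}K^{3/4}+(KB_2)^{1/2}$, so
\[
B_2\lesssim K+R^{1/4}K^{3/4}.
\]
Suppose now that $K\le (R^{1/2})^{1-1/k}$. Then the last term of \eqref{eq:HS} is
\[
\lesssim N^{\frac12}K^{1-\frac1{4k}}R^{\frac1{4k}}\le N+K^{2-\frac1{2k}}R^{\frac1{2k}}\le N+R^{\frac12}K^{1-\frac1{2k}}.
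\]
Theorem \ref{thm:small} follows from \eqref{eq:basic} and \eqref{eq:duality}, with $R=Q^{2n}$ or $R=\max\kC_{\pi\times\tilde\pi'}$. \qed

\section{Classes of representations}\label{sec:classes}

From now on $n\ge2$. Fix $0<\eta<\frac1{100}$, and let $c_0=c_0(n,F,\eta)\in(0,\frac12)$ be the constant chosen in the proof of Lemma \ref{lem:test}. Let $\kd$ be the different of $F$. Given a conductor $\kq$ with $\N\kq\le Q$, put $Q_\kp=\N\kp^{1+\mathrm{ord}_\kp\kq}$ for $\kp\mid\kq\kd$, and $Q_v=Q$ for $v\mid\infty$. The product of the $Q_v$ is $Q^{O(1)}$. By the divisor bound, $\prod_v(A\log Q_v)^A\lesssim1$ for each fixed $A$.

\subsection{Separation of variables}

\begin{definition}
A \emph{class} is a nonempty set $T\subseteq\F_n(Q)$ whose members have a common conductor $\kq$ and satisfy the following condition. At each $v\mid\kq\kd\infty$, the constituents in \eqref{eq:local} can be numbered so that $\delta_i$ is independent of $\pi\in T$, and $|z_i(\pi)-z_i(\pi')|\le c_0/\log Q_v$ for $\pi,\pi'\in T$.
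\end{definition}

In each class choose a base point $\pi_T$, and put $a_T=\max(\frac14,\max_{v\mid\infty}\theta_v(\pi_T))$. Then $(T,a_T)$ is admissible. We abbreviate $U_T(X)=U_\infty(T,a_T;X)$.

\begin{lemma}\label{lem:count}
The set $\F_n(Q)$ is a disjoint union of $\lesssim Q^2$ classes. If $\pi,\pi'$ lie in one class, then $\kC_{\pi\times\tilde\pi'}\ll Q^{2n-2}$.
\end{lemma}

\begin{proof}
We first show that at a prime $\kp$ there are $O(\N\kp^c)$ representatives $\rho$ of degree at most $n$ and conductor exponent at most $c$. By the local Langlands correspondence, we may count irreducible representations of the Weil group up to unramified twist. Each is induced from a primitive representation $\rho_0$ over an extension $E/F_\kp$ of degree at most $n$. There are $O(1)$ such fields. If $q_E$ is the size of the residue field of $E$, the formula for the conductor of an induced representation gives $q_E^{c(\rho_0)}\le\N\kp^c$.

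The dimension of $\rho_0$ is a power of the residue characteristic \cite[Section 2.2]{Tate}. If that characteristic exceeds $n$, then $\rho_0$ is a character, and it has at most $\N\kp^c$ possible restrictions to $\mO_E^\times$. Otherwise $E$ belongs to a finite list. By primitivity and Jordan's theorem, the projective image of $\rho_0$ has bounded order. So $\rho_0=\rho_1\otimes\chi$, where $\rho_1$ belongs to a finite list and $c(\chi)\le c(\rho_0)+O(1)$. The count follows in this case too.

The conductor exponent of $\St_\ell(\rho)$ is at least that of $\rho$. For fixed $\kq$, there are therefore $\lesssim\N\kq$ ways to choose all the $\delta_i$ at the primes dividing $\kq\kd$, together with cells of diameter $c_0/\log Q_\kp$ for the $z_i$.

At infinity, a character of $\R^\times$ has conductor $\asymp1+|z|$. A discrete series of $\GL_2(\R)$ or a character of $\CC^\times$, indexed by an integer $l$, has conductor $\asymp(1+|l|+|z|)^2$. In each case there are $\lesssim Y$ choices of $\delta$ and of a cell for $z$ with conductor at most $Y$. A dyadic decomposition gives $\lesssim Q/\N\kq$ choices for all the archimedean data. Summing over $\N\kq\le Q$ proves the first claim.

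The arithmetic conductor of $\pi\times\tilde\pi'$ is constant on a class. It divides $\kq^{2n-2}$ by the bound of Bushnell and Henniart \cite[Theorem B.1]{BTZ}, applied to $\pi\times\tilde\pi$. At $v\mid\infty$, restrict the parameters of $\pi_v$ and $\pi_v'$ to $\CC^\times$, obtaining characters $\chi_i$ and $\chi_i'$ for $1\le i\le n$. For $\chi(y)=(y/|y|)^l(y\bar y)^t$, put $\langle\chi\rangle=(1+|l|+|t|)^{[F_v:\R]}$. Since $\langle\chi_i/\chi_i'\rangle\ll1$,
\[
\kC(\pi_v\times\tilde\pi_v')\asymp\prod_{i,j}\langle\chi_i/\chi_j'\rangle\ll\prod_{i\ne j}\langle\chi_i\rangle\langle\chi_j\rangle\asymp\kC(\pi_v)^{2n-2}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:separate}
Let $\mS$ be a disjoint union of classes $T$, and let $R$ be as in Section \ref{sec:reflection}. For $N\ge1$,
\[
\|\mE_\mS(N)\|\ll1+Q^{O(\eps)}NR^{-1/2}\sum_TU_T(Q^\eps R/N).
\]
\end{lemma}

\begin{proof}
Every pair in $T\times T'$ allows $\beta=a_T+a_{T'}+\eps$. We examine the three factors of \eqref{eq:gamma} on this block. The conductor is constant. The root number is a product of factors $\eps(\frac12-z_i-\bar{z_j'},\delta_i\times\tilde\delta_j',\psi_v)$, each an exponential function of its first argument. So it has the form $\xi(\pi)\xi'(\pi')$, and we can take $|\xi|=|\xi'|=1$.

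Let $s$ lie on the contour in \eqref{eq:reflect}. The product of the last two factors of \eqref{eq:gamma} is holomorphic in the variables $z_i,\bar{z_j'}$ on the polydisc of radius $\eps/4$ about their values at the base points. By Stirling's formula, it satisfies \eqref{eq:stirling} there. The variables actually move by at most $1/\log Q$, so we may expand in a Taylor series.

This writes $\gamma_{\pi,\pi'}(s)=\sum_m c_m\xi_m(\pi)\xi_m'(\pi')$, with $|\xi_m|,|\xi_m'|\le1$ and with $\sum|c_m|$ bounded by the right side of \eqref{eq:stirling}. By \eqref{eq:reflect} and \eqref{eq:block2}, the $T\times T'$ block of $\mE_\mS(N)$ has norm
\[
\ll Q^{O(\eps)}NR^{-1/2}U_T(X)^{1/2}U_{T'}(X)^{1/2},
\]
up to a negligible error. A matrix whose blocks have norms at most $u_Tu_{T'}$ has norm at most $\sum_T u_T^2$.
\end{proof}

\subsection{Classes that are far from tempered}
For a class of conductor $\kq$, let $\Sigma$ consist of the archimedean places, the primes dividing $\kd$, and the primes whose square divides $\kq$. Call the class \emph{regular} if $\theta_v(\pi)\le\frac14+\eta$ for all its members $\pi$ and all $v\in\Sigma$.

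\begin{proposition}\label{prop:exceptional}
Every class is a disjoint union of $\lesssim1$ classes $T$, each of which is regular or satisfies $B(T)\lesssim Q^{(5n-4)/8}$.
\end{proposition}

\begin{proof}
We will arrange that each irregular piece $T$ has a number $Y\in[Q^{1/4},Q^{n/4}]$ such that
\begin{equation}\label{eq:growth}
Y^{1/2+2\eta}U_T(X)\lesssim U_T(YX)\qquad(X\le Q^{O(1)}).
\end{equation}
The members with $\theta_v(\pi)>\frac14+\eta$ for some $v\mid\infty$ form one piece. For it we have $a_T>\frac14+\eta$, and \eqref{eq:growth} holds with $Y=Q^{1/4}$ by the definition of $U_T$.

Next suppose that $\theta_\kp(\pi)>\frac14+\eta$ for a prime $\kp\in\Sigma$. Then $q:=\N\kp\le Q^{1/2}$. Some $X_\iota(\pi)$ has an element of modulus at least $q^{e(1/4+\eta)}$, where $e=e_\iota$. Let $m$ be the number of its elements of modulus greater than $1$. They come from constituents with $\re z_i>0$, and these are matched by constituents with $\re z_i<0$. Hence $em\le n/2$, and $q^{em}\le Q^{n/4}$.

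Let $J\ge0$ be the largest integer with $q^{e(J+m)}\le Q^{n/4}$. Tur\'an's second main theorem \cite[Chapter 5]{Mon} says that for any $x_1,\ldots,x_m\in\CC$, there is an integer $j\in[J+1,J+m]$ with $|\sum x_i^j|\gg_m(J+1)^{-m}\max|x_i|^j$. Apply it to the $m$ large elements, and put $Y=q^{ej}\le Q^{n/4}$. Since $j\ge(J+m+1)/(m+1)$ and $m+1\le n$, we have $Y\ge Q^{1/4}$. The other elements contribute at most $n$ to the power sum, so
\[
y_\pi:=\sum_{x\in X_\iota(\pi)}x^j\quad\text{satisfies}\quad|y_\pi|^2\gtrsim Y^{1/2+2\eta}.
\]
Group these $\pi$ according to a choice of $(\kp,\iota,j)$, for which there are $\lesssim1$ possibilities. Writing \eqref{eq:euler} as the exponential of its logarithm shows that $H(\kp^{ej})\succeq j^{-1}yy^*$. On each group $T$, Lemma \ref{lem:product} and \eqref{eq:schur} now give $Y^{1/2+2\eta}\Delta_T(M)\lesssim\Delta_T(YM)$. This implies \eqref{eq:growth}. The remaining members form a regular class.

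Assume \eqref{eq:growth}, and put $R=Q^{2n-2}$ and $X_0=Q^\eps R^{1/2}$. For $N\le R^{1/2}$ we use $\|\mE_T(N)\|\lesssim N+\Delta_T(4N)$, and for larger $N$ we use Lemma \ref{lem:separate}. Since $X^{-1/2}U_T(X)$ is nondecreasing,
\[
B(T)\ll Q^{O(\eps)}\big(R^{1/4}+X_0^{-1/2}U_T(X_0)\big).
\]
By \eqref{eq:growth} and Lemma \ref{lem:weighted} with $k=1$, we have $X_0^{-1/2}U_T(X_0)\lesssim Y^{-2\eta}((YX_0)^{1/2}+B(T))$. When $\eps$ is small in terms of $\eta$, the term with $B(T)$ can be absorbed on the left. Thus $B(T)\lesssim R^{1/4}Q^{n/8}=Q^{(5n-4)/8}$.
\end{proof}

\section{Local Rankin--Selberg integrals}\label{sec:local}

Let $T$ be a regular class, and put $\sigma=\frac12+4\eta$. Let $\psi=\prod\psi_v$ be the standard character of $F\backslash\A_F$, and let $N_n\subset\GL_n$ be the upper unipotent subgroup. Write $e_1,\ldots,e_n$ for the standard row vectors. Let $f_v$ be the indicator function of $\mO_v^n$ at finite places and the self-dual Gaussian at infinite places. Then $\hat f_v\ge0$, and $\hat f_v=f_v$ for $v\nmid\kd$. At finite places, Haar measures on $\GL_n$ and $N_n$ give the integral points volume $1$.

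Suppose that we have chosen a smooth Whittaker function $W_\pi\in\mathcal W(\pi_v,\psi_v)$ for each $\pi\in T$. Define the matrix
\[
\Psi_v(s)_{\pi,\pi'}=\int_{N_n(F_v)\backslash\GL_n(F_v)}W_\pi(g)\bar{W_{\pi'}(g)}f_v(e_ng)|\det g|^s\,dg .
\]
Define $\tilde\Psi_v(s)$ in the same way from $\hat f_v$ and $\tilde W_\pi(g)=W_\pi(w_0\,{}^tg^{-1})$, where $w_0$ is the long Weyl element. We use the following facts from \cite{JPSS,J09}. The quotient $\Psi_v(s)_{\pi,\pi'}/L(s,\pi_v\times\tilde\pi_v')$ is entire, and is a Laurent polynomial in $\N\kp^{-s}$ when $v=\kp$. The entries are bounded in vertical strips away from their poles, and
\begin{equation}\label{eq:localFE}
\tilde\Psi_v(1-s)_{\pi,\pi'}=\pm\gamma(s,\pi_v\times\tilde\pi_v',\psi_v)\Psi_v(s)_{\pi,\pi'}.
\end{equation}
The integrals converge absolutely for $\re s>2\max_{\pi\in T}\theta_v(\pi)$.

\begin{lemma}\label{lem:simple}
Let $v=\kp\notin\Sigma$, $\kp\mid\kq$, and $q=\N\kp$. The $W_\pi$ can be chosen so that
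\[
\Psi_v(s)_{\pi,\pi'}=q^{(n-1)(s-1)}L(s,\pi_v\times\tilde\pi_v'),\qquad\tilde\Psi_v(s)_{\pi,\pi'}=\xi_\pi\bar{\xi_{\pi'}}\,q^{(n-1)(s-1)}L(s,\tilde\pi_v\times\pi_v'),
\]
where $|\xi_\pi|=1$.
\end{lemma}

\begin{proof}
The conductor exponent is $1$. So $\pi_v$ has a single ramified constituent, which is a character or an unramified twist of $\St_2$. In both cases $\pi_v\times\tilde\pi_v'$ has conductor exponent $2n-2$.

Let $K_0$ consist of the $\gamma\in\GL_n(\mO_v)$ with last row congruent to $(0,\ldots,0,*)$ modulo $\kp$. The newvector $W_\pi^\circ$, normalized by $W_\pi^\circ(1)=1$, transforms under $\gamma\in K_0$ by $\omega_\pi(\gamma_{nn})$ \cite{JPSS81}. Let $\varpi$ be a uniformizer, $d=\diag(\varpi,\ldots,\varpi,1)$, and $W_\pi(g)=W^\circ_\pi(gd)$. Since $dK_0d^{-1}={}^tK_0$, the function $\tilde W_\pi$ transforms under $K_0$ by $\omega_\pi(\gamma_{nn})^{-1}$.

Every double coset in $N_n\backslash\GL_n/K_0$ contains some $aw_j$. Here $a=\diag(a_1,\ldots,a_n)$, and $w_j$ is a permutation matrix with $e_jw_j=e_n$ and $w_n=1$. Suppose that $W_\pi^\circ$ or $\tilde W_\pi$ is nonzero at $aw_j$. Testing against the simple root subgroups gives $|a_i|\le|a_{i+1}|$ for $i\ne j$, and $|a_j|\le q|a_{j+1}|$ if $j<n$. If $e_naw_j\in\mO_v^n$, it follows that $|\det a|\le q^{n-1}$. If $e_naw_j\in\mO_v^nd$, then $|\det a|\le1$, with equality only for $aw_j\in K_0$. Therefore
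\[
\frac{\Psi_v(s)_{\pi,\pi'}}{L(s,\pi_v\times\tilde\pi_v')}=q^{(n-1)s}P(q^{-s}),\qquad\frac{\tilde\Psi_v(s)_{\pi,\pi'}}{L(s,\tilde\pi_v\times\pi_v')}=q^{(n-1)s}\tilde P(q^{-s})
\]
for polynomials $P,\tilde P$ with $P(0)=\vol(K_0)$.

Now \eqref{eq:localFE} reads $\tilde P(q^{s-1})=\xi(\pi,\pi')P(q^{-s})$, where $|\xi(\pi,\pi')|=1$. So both polynomials are constant. The matrix $\xi$ is positive semi-definite, being a positive multiple of the leading coefficient of $\tilde\Psi_v$. Its entries have modulus $1$, so $\xi(\pi,\pi')=\xi_\pi\bar{\xi_{\pi'}}$. Finally, multiply each $W_\pi$ by $(q^{n-1}\vol K_0)^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:test}
Let $v\in\Sigma$. If $c_0$ is small enough, then the $W_\pi$ can be chosen so that the following statements hold for all $\pi\in T$, with $\kappa_v=\max_{\pi\in T}\Psi_v(\sigma)_{\pi,\pi}$.
\begin{enumerate}
\item[(i)] $\Psi_v(1)_{\pi,\pi}\asymp1$ and $\tilde\Psi_v(1)_{\pi,\pi}\asymp1$.
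\item[(ii)] $\kappa_v\gg\kC(\pi_v)^{-(n-1)/2}$.
\item[(iii)] $\tilde\Psi_v(\sigma)_{\pi,\pi}\ll Q_v^{O(\eta)}\kappa_v$.
\item[(iv)] $\Psi_v(\sigma)\succeq yy^*$ for a vector $y$ with $|y_\pi|^2\gg\kappa_v$.
\end{enumerate}
The implied constants depend only on $n$, $F$, and $\eta$.
\end{lemma}

\begin{proof}
Embed $\GL_{n-1}$ in the upper left corner of $\GL_n$. Fix a nonzero $u\in C_c^\infty(N_{n-1}\backslash\GL_{n-1},\bar\psi_v)$. At a finite place $v\nmid\kd$, take $u$ to be supported on $N_{n-1}\GL_{n-1}(\mO_v)$ and equal to $1$ on $\GL_{n-1}(\mO_v)$. The Kirillov model contains all such functions \cite{GK}, \cite[Proposition 5]{J10}. We may therefore choose $W_\pi$ so that $\tilde W_\pi$ restricts to $u$.

\emph{A spectral formula.} For $x\in F_v^n$ with $x_n\ne0$, put $c=x_n^{-1}(x_1,\ldots,x_{n-1})$ and $\bar n_c=\left(\begin{smallmatrix}1&0\\c&1\end{smallmatrix}\right)$. We use the coordinates $g=x_nh\bar n_c$, with $h\in N_{n-1}\backslash\GL_{n-1}$. Then $e_ng=x$ and $dg=|\det g|^{-1}dh\,dx$, where $dx$ is scaled by a constant $\asymp1$. The dual of the Whittaker function $W_\pi(\,\cdot\,\bar n_c)$ restricts to $\psi_v(e_{n-1}h\,{}^tc)u(h)$, which is independent of $\pi$.

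Let $\frac12+3\eta\le s\le1$. The standard gauge estimate bounds $W_\pi(h\bar n_c)$, on the diagonal torus of $\GL_{n-1}$, by the square root of the modular character of its Borel subgroup times $|\det h|^{1/2-\theta_v(\pi)-\eps}$, with rapid decay as any simple root grows. Since $s>2\theta_v(\pi)$, the function $W_\pi(h\bar n_c)|\det h|^{(s-1)/2}$ lies in the Harish-Chandra Schwartz space. The Whittaker--Plancherel formula \cite[Section 2]{BP} therefore applies to it.

For tempered $\tau$ and $W_\tau\in\mathcal W(\tau,\bar\psi_v)$, the functional equation for $\GL_n\times\GL_{n-1}$ \cite{JPSS,J09} gives
\[
\int W_\pi(h\bar n_c)W_\tau(h)|\det h|^{\frac{s-1}2}dh=\pm\gamma(\tfrac s2,\pi_v\times\tau,\psi_v)^{-1}\int u_{c,s}(h)\tilde W_\tau(h)\,dh,
\]
where $u_{c,s}(h)=\psi_v(e_{n-1}h\,{}^tc)u(h)|\det h|^{(1-s)/2}$ and the sign depends only on $\tau$. Let $\nu_{c,s}$ be the spectral measure of $u_{c,s}$, indexed by $\tau$. Its mass is $\|u_{c,s}\|^2\asymp1$. We obtain
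\begin{equation}\label{eq:spectral}
\Psi_v(s)_{\pi,\pi'}=\iint m_\pi\bar{m_{\pi'}}\,d\nu_{c,s}(\tau)\,f_v(x)|x_n|^{n(s-1)}dx,\qquad m_\pi=\frac{\omega_\pi(x_n)}{\gamma(\frac s2,\pi_v\times\tau,\psi_v)}.
\end{equation}
At $s=1$ we have $|m_\pi|=1$. At $s=\sigma$, the point $s/2$ is at distance at least $\eta$ from the zeros and poles of the gamma factor. Hence
\begin{equation}\label{eq:msize}
|m_\pi|^2\asymp\kC(\pi_v\times\tau)^{\sigma-1},\qquad\text{where}\quad 1\ll\kC(\pi_v\times\tau)\ll\kC(\pi_v)^{n-1}\kC(\tau)^n.
\end{equation}

We also have
\begin{equation}\label{eq:moment}
\int\kC(\tau)\,d\nu_{c,s}(\tau)\ll(1+|c|)^{O(1)}.
\end{equation}
At a finite place, $u_{c,s}$ is fixed by a principal congruence subgroup of level $\kp^l$ with $\N\kp^l\ll1+|c|$. A representation $\tau$ with such a fixed vector has conductor exponent at most $(n-1)l$. At an infinite place, $\kC(\tau)$ is bounded by a power of the lowest eigenvalue on $\tau$ of a fixed elliptic operator \cite[Section 2.6]{MV}. Each Sobolev norm of $u_{c,s}$ is bounded by a power of $1+|c|$, and \eqref{eq:moment} follows.

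\emph{Proof of (i) and (ii).} The estimate for $\Psi_v(1)$ follows from \eqref{eq:spectral}. The $L^2$ norm of the restriction to $\GL_{n-1}$ is $\GL_n$-invariant \cite{Ber,Bar}. So the same coordinates give $\tilde\Psi_v(1)_{\pi,\pi}=\|u\|^2\int\hat f_v\asymp1$. For (ii), restrict \eqref{eq:spectral} to $|x_n|\asymp1$, $|c|\le1$, and $\kC(\tau)\ll1$. By \eqref{eq:moment} this region has measure $\gg1$, and we apply \eqref{eq:msize}.

\emph{Proof of (iii).} Fix $\pi$, and write $\Psi$, $\tilde\Psi$, $L$, $\gamma$ for the local functions attached to the pair $(\pi,\pi)$. The poles of $L$ lie in $\re s\le\frac12+2\eta$. At a finite place put $p(s)=L(s)^{-1}$. At an infinite place put $p(s)=\prod_\varrho(s-\varrho)/(s-\varrho+3)$, where $\varrho$ runs with multiplicity over the poles of $L$ with $\re\varrho>-1$.

Then $p\Psi$ is holomorphic and bounded in $0\le\re s\le1$, and $|p(s)|\asymp1$ for $\re s\ge\frac12+3\eta$. From the Euler factors or Stirling's formula,
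\[
|p(s)/\gamma(s)|\asymp\kC(\pi_v\times\tilde\pi_v|\det|^{i\im s})^{\re s-1/2}\qquad(0\le\re s\le1-\sigma).
\]
By (i) and \eqref{eq:localFE}, $p\Psi\ll1$ on the lines $\re s=0$ and $\re s=1$. The three lines theorem gives
\begin{equation}\label{eq:apriori}
\Psi(\tfrac12+3\eta)\ll1.
\end{equation}
On $\re s=\sigma$ we have $p\Psi\ll\kappa_v$. A second application gives $(p\Psi)(1-\sigma)\ll\kappa_v^{(1-\sigma)/\sigma}$. By \eqref{eq:localFE} and (ii), we conclude that $\tilde\Psi(\sigma)\ll Q_v^{O(\eta)}\kappa_v$.

\emph{Proof of (iv).} Choose $\pi_*\in T$ with $\Psi_v(\sigma)_{\pi_*,\pi_*}=\kappa_v$. Let $\Omega$ be the set of $(x,\tau)$ with
\[
|x_n|\ge Q_v^{-A},\qquad\max_i|x_i|\le Q_v^A,\qquad\kC(\tau)\le Q_v^{A'}.
\]
The contribution of the excluded $x$ to $\Psi_v(s)_{\pi_*,\pi_*}$ is a logarithmically convex function of $s$. It is $O(Q_v^{-A})$ at $s=1$, and $O(1)$ at $s=\frac12+3\eta$ by \eqref{eq:apriori}. So it is $O(Q_v^{-2\eta A})$ at $s=\sigma$. For the other $x$, the excluded $\tau$ contribute $O(Q_v^{O(A)-A'})$, by \eqref{eq:msize} and \eqref{eq:moment}. Since $Q_v\ge2$ and $\kappa_v\gg Q_v^{-n}$, we can fix $A$ and $A'$, depending only on $n,F,\eta$, so that $\Omega$ contributes at least $\kappa_v/2$.

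At $s=\sigma$ we have
\[
m_\pi=\prod_i\omega_{\delta_i}(x_n)|x_n|^{-z_i\deg\delta_i}\gamma(\tfrac\sigma2-z_i,\delta_i\times\tau,\psi_v)^{-1}.
\]
Consider the segment joining the parameters of $\pi$ to those of $\pi_*$. Along it, $\eta\le\re(\frac\sigma2-z_i)\le\frac12+3\eta$, and these gamma factors have no zeros or poles in the strip $0<\re s<1$. On $\Omega$, the partial derivatives of $\log m_\pi$ in the $z_i$ are therefore $O(\log Q_v)$ along the segment. We now fix $c_0$ so small that $|m_\pi/m_{\pi_*}-1|\le\frac12$ on $\Omega$.

By \eqref{eq:spectral}, $\Psi_v(\sigma)$ is the Gram matrix of the $m_\pi$. Let $y_\pi$ be the inner product of $m_\pi$ with the unit vector in the direction of $m_{\pi_*}\mathbf 1_\Omega$. Then $\Psi_v(\sigma)\succeq yy^*$ and $|y_\pi|^2\ge\kappa_v/8$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

\subsection{The Eisenstein series}
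Let $m=n[F:\Q]$, $f=\prod f_v$, and $[G]=\GL_n(F)\backslash\GL_n(\A_F)^1$. For $g\in[G]$ and $X>0$, put
\[
\Theta(g,X)=\sum_{0\ne\xi\in F^n}f(X^{-1/m}\xi g),\qquad E(g,s)=\int_0^\infty\Theta(g,X)X^{-s}\frac{dX}X\qquad(\re s>1),
\]
where $X^{-1/m}$ acts at the infinite places. Define $\Theta^*$ in the same way from $\hat f$ and ${}^tg^{-1}$. The function $\Theta$ is a Gaussian sum over the nonzero points of a lattice $\Lambda_g\subset\R^m$ of covolume $\asymp1$. Up to a constant, $\Theta^*$ is the corresponding sum over the dual lattice. Poisson summation gives the continuation
\begin{equation}\label{eq:eis}
E(g,s)=\int_0^1\big(\Theta(g,X)X^{-s}+\Theta^*(g,X)X^{s-1}\big)\frac{dX}X+\frac{\hat f(0)}{s-1}-\frac{f(0)}s.
\end{equation}
Let $h(g)^{-1/m}$ and $h^*(g)^{-1/m}$ be the lengths of the shortest nonzero vectors in $\Lambda_g$ and in its dual.

\begin{lemma}\label{lem:eis}
We have $E(g,\sigma)\ll h(g)^\sigma+h^*(g)^\sigma$.
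\end{lemma}

\begin{proof}
Let $\lambda_1\le\cdots\le\lambda_m$ be the successive minima of $\Lambda_g$. Then $\prod\lambda_i\asymp1$, $h=\lambda_1^{-m}$, and $h^*\asymp\lambda_m^m$. Suppose that exactly $j\ge1$ minima are at most $t$. The number of nonzero points of length at most $t$ is $\ll\prod_{i\le j}t/\lambda_i\le t^mh$.

If $j\le m/2$, this product is at most $(t^mh)^{1/2}$. If $j>m/2$, it is $\asymp t^m\prod_{i>j}\lambda_i/t\ll t^m+(t^mh^*)^{1/2}$. Put $h_1=h+h^*\gg1$. By partial summation, $\Theta(g,X)\ll\min(Xh_1,(Xh_1)^{1/2})$ for $X\le1$. The same bound holds for $\Theta^*$. Insert these bounds in \eqref{eq:eis}.
\end{proof}

\subsection{Regular classes}

\begin{proposition}\label{prop:regular}
If $T$ is a regular class, then $B(T)\ll Q^{O(\eta)}\big(|T|+Q^{(n-1)/2}|T|^{1/4}\big)$.
\end{proposition}

\begin{proof}
Write $K=|T|$, $B=B(T)$, and $R=Q^{2n-2}$. Let $q_1$ be the product of the norms of the primes that divide $\kq$ and lie outside $\Sigma$. Let $\phi_\pi\in\pi$ be the cusp form whose local Whittaker functions are those of Lemmas \ref{lem:simple} and \ref{lem:test}, and are the normalized spherical ones elsewhere. Let $\Psi(s)$ be $q_1^{(n-1)(s-1)}$ times the entrywise product of the $\Psi_v(s)$ over $v\in\Sigma$. Put
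\[
\kappa=q_1^{(n-1)(\sigma-1)}\prod_{v\in\Sigma}\kappa_v\gtrsim Q^{-(n-1)/2}=R^{-1/4}.
\]
With a suitable normalization of $dg$, depending only on $n$ and $F$, unfolding \cite{JS} gives
\begin{equation}\label{eq:RS}
\Big(\int_{[G]}\phi_\pi\bar{\phi_{\pi'}}\,E(g,s)\,dg\Big)_{\pi,\pi'}=\mL^\Sigma(s)\circ\Psi(s).
\end{equation}
Here $\mL^\Sigma$ omits the Euler factors in $\Sigma$. Taking residues at $s=1$ shows that $\|\phi_\pi\|\lesssim1$. Let $b\in\CC^T$ be a unit vector, and put $\Phi=\sum b_\pi\phi_\pi$. The $\phi_\pi$ are orthogonal, so $\|\Phi\|\lesssim1$.

\emph{Step 1: the mass of $\Phi$ in the cusp.} If $h(g)\ge1/X$, then $\Theta(g,X')\gg1$ for $X'\ge X$. Average over $X\le X'\le2X$ and unfold. This gives
\[
\int_{h\ge1/X}|\Phi|^2\ll\int_{\substack{N_n(\A_F)\backslash\GL_n(\A_F)\\|\det g|^{-1}\le2X}}|W_\Phi(g)|^2f(e_ng)\,dg,
\]
where $W_\Phi$ is the Whittaker function of $\Phi$. Fix the component $g_\Sigma$. By Lemma \ref{lem:simple} and the unramified computation, the integral over the other places is a Hermitian form in the numbers $b_\pi W_{\pi,\Sigma}(g_\Sigma)$. Its matrix is $q_1^{1-n}\sum H(\kn)$, where $\kn$ is prime to $\Sigma$ and $\N\kn\le2Xq_1^{n-1}|\det g_\Sigma|$. Therefore
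\begin{equation}\label{eq:mass}
\int_{h\ge1/X}|\Phi|^2\ll q_1^{1-n}\max_{\pi\in T}\int\Delta_T(2Xq_1^{n-1}|\det g_\Sigma|)\,|W_{\pi,\Sigma}(g_\Sigma)|^2f_\Sigma(e_ng_\Sigma)\,dg_\Sigma.
\end{equation}

For every $M>0$, we have
\[
\Delta_T(M)\lesssim\min\big(BM,\ K^{1/2}M+(KB)^{1/2}M^\sigma\big).
\]
Indeed, $\Delta_T(M)=0$ for $M<1$. The first bound follows from \eqref{eq:basic}, as does the second when $M\ge B^2$. For $M\le B^2$, the second follows from Lemma \ref{lem:weighted} with $k=2$. Inserting this in \eqref{eq:mass}, and using $\|\Phi\|\lesssim1$, we get
\[
\int_{h\ge1/X}|\Phi|^2\lesssim\min\big(1,\ BX,\ K^{1/2}X+(KB)^{1/2}\kappa X^\sigma\big).
\]
Multiply by $X^{-\sigma}$ and sum over $X=1,\frac12,\frac14,\ldots$, using the middle bound when $X<B^{-3}$. The result is
\[
\int_{[G]}|\Phi|^2h^\sigma\lesssim K^{\sigma/2}+(KB)^{1/2}\kappa.
\]

The same argument applies to $\Phi({}^tg^{-1})$, whose Whittaker function is $\tilde W_\Phi$, with $\hat f$ in place of $f$. By Lemma \ref{lem:simple} and Lemma \ref{lem:test}(i),(iii), it bounds $\int|\Phi|^2(h^*)^\sigma$ by the same quantity times $Q^{O(\eta)}$. The matrix \eqref{eq:RS} is Hermitian at $s=\sigma$, so Lemma \ref{lem:eis} now bounds its norm.

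The omitted Euler factors at $s=\sigma$ form a positive semi-definite matrix. Its diagonal entries are $\lesssim1$, by regularity. Restoring them with \eqref{eq:schur}, we conclude that
\begin{equation}\label{eq:upper}
\|\mL(\sigma)\circ\Psi(\sigma)\|\ll Q^{O(\eta)}\big(K^{1/4}+(KB)^{1/2}\kappa\big)\ll Q^{O(\eta)}\kappa Z,
\end{equation}
where $Z=(KR)^{1/4}+(KB)^{1/2}$.

\emph{Step 2: removing the local factors.} Let $N_1=4(KR)^{1/2}$. For $N\ge N_1/4$, Lemma \ref{lem:separate} and Lemma \ref{lem:weighted} with $k=2$ give
\begin{equation}\label{eq:long}
N^{-1/2}\|\mE_T(N)\|\lesssim(KR/N)^{1/2}+(KB)^{1/2}\le Z.
\end{equation}
Split the integral \eqref{eq:mellin} at $N_1$. Since $N_1^{1-\sigma}\ll Z$, we obtain
\[
\|\hat w(\sigma)\mL(\sigma)-\mG\|\lesssim Z,\qquad\text{where}\quad\mG=\int_0^{N_1}G_T^w(N)N^{-\sigma}\frac{dN}N\succeq0.
\]
By Lemma \ref{lem:test}(iv) and both parts of \eqref{eq:schur},
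\[
\kappa\|\mG\|\lesssim\|\mG\circ\Psi(\sigma)\|\lesssim\|\mL(\sigma)\circ\Psi(\sigma)\|+\kappa Z.
\]
So $\|\mG\|\ll Q^{O(\eta)}Z$, by \eqref{eq:upper}.

For $\N\kn\le N_1$, the matrix $H(\kn)$ has weight $\gg\N\kn^{-\sigma}$ in $\mG$. Hence for $N\le N_1/4$,
\[
\|\mE_T(N)\|\lesssim N+\Delta_T(4N)\ll N+N^\sigma\|\mG\|\ll Q^{O(\eta)}N^{1/2}Z.
\]
Together with \eqref{eq:long}, this shows that $B\ll Q^{O(\eta)}((KR)^{1/4}+(KB)^{1/2})$. Solving for $B$ proves the proposition.
\end{proof}

\subsection{Summing over classes}
Let $n\ge4$ and $K=|\mS|$. By Lemma \ref{lem:count} and Propositions \ref{prop:exceptional} and \ref{prop:regular}, we can split $\mS$ into $\lesssim Q^2$ classes $T$ with
\[
B(T)\ll Q^{O(\eta)}\big(|T|+Q^{\frac{n-1}2}|T|^{\frac14}+Q^{\frac{5n-4}8}\big)\ll Q^{O(\eta)}\big(|T|+Q^{\frac{2(n-1)}3}\big).
\]
Here we used that $(5n-4)/8\le2(n-1)/3$ for $n\ge4$.

Apply Lemma \ref{lem:separate} with $R=Q^{2n}$, and then Lemma \ref{lem:weighted} with $k=2$. Since $\sum|T|^{1/2}\lesssim QK^{1/2}$, we find that
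\begin{align*}
\|\mE_\mS(N)\|&\lesssim Q^n\sum_T|T|^{1/2}+N^{1/2}\sum_T(|T|B(T))^{1/2}\\
&\ll Q^{O(\eta)}\big(Q^{n+1}K^{1/2}+N^{1/2}K+N^{1/2}Q^{\frac{n+2}3}K^{1/2}\big)\\
&\ll Q^{O(\eta)}\big(N+K^2+Q^{n+1}K^{1/2}+Q^{\frac{2(n+2)}3}K\big).
\end{align*}
The last term equals $(Q^{n+2}K^{1/2})^{2/3}(K^2)^{1/3}$. As $\eta$ is arbitrary, \eqref{eq:main1} follows from \eqref{eq:basic} and \eqref{eq:duality}.

For $N\ge Q^n$, we use the same two lemmas with $k=1$. For $N\le Q^n$, we use $\Delta_\mS\le\sum_T\Delta_T$, which holds by positivity, together with \eqref{eq:basic}. In both cases,
\[
\|\mE_\mS(N)\|\lesssim Q^2\min(N,Q^n)+N^{1/2}\sum_TB(T)\ll Q^{O(\eta)}N^{1/2}\big(Q^{\frac n2+2}+K+Q^{\frac{2(n+2)}3}\big).
\]
Since $\frac n2+2\le\frac23(n+2)$ for $n\ge4$, this proves \eqref{eq:main2}. \qed

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

Let $p$ be a large prime. Apply the limit multiplicity theorem for congruence subgroups of $\mathrm{SL}_n(\Z)$ \cite{FL} to $\Gamma_0(p)$. It gives $\gg p^{n-1}$ representations $\pi\in\F_n$ of conductor $p$ and trivial central character, with $\pi_\infty$ tempered and of bounded conductor. Here we use that residual representations are not tempered at infinity, and that forms of level $1$ contribute $O(1)$.

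Take $Q\asymp p$. Each $\pi_p$ consists of one unitary unramified twist of $\St_2$ and $n-2$ unramified characters. By the pigeonhole principle, these representations contain a class $\mS$ of size $K=p^{n-1+o(1)}$. For $\pi,\pi'\in\mS$, we have $\kC_{\pi\times\tilde\pi'}\asymp R:=p^{2n-2}$.

For $p\nmid d$, the partitions with $n$ equal parts in \eqref{eq:cauchy} show that $H(d^n)$ dominates the matrix with all entries $1$. Let $M=K^\delta$. Then $\|G^w_\mS(M)\|\gg KM^{1/n}$. The main term is $\lesssim M\le K$, so $\|\mE_\mS(M)\|\gg KM^{1/n}$.

Every pair in $\mS$ allows $\beta=\eps$. Apply \eqref{eq:reflect} at length $M$ with this $\beta$, and separate the variables as in Lemma \ref{lem:separate}. By \eqref{eq:stirling} and \eqref{eq:block},
\[
\|\mE_\mS(M)\|\ll 1+Q^{O(\eps)}MR^{-1/2}\Delta_\mS(N),\qquad N=Q^\eps R/M.
\]
Since $K=R^{1/2+o(1)}$, it follows that
\begin{equation}\label{eq:lower}
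\Delta_\mS(N)\gg Q^{-O(\eps)}NM^{1/n}.
\end{equation}

Let $G^\flat(N)$ be the part of $G_\mS(N)$ that uses only the multisets $X_{(1,1)}(\pi)$, which are the nonzero parameters of the standard $L$-function. The only other nonempty multiset is $X_{(1,2)}(\pi)$ at $p$, which has one element, of modulus $1$. So $G_\mS(N)=\sum_{j\ge0}D^jG^\flat(N/p^j)(D^*)^j$ for a unitary diagonal matrix $D$. There are $O(1)$ nonzero terms, and thus $\|G^\flat(N)\|\gg\Delta_\mS(N)$.

Suppose that $\pi_0\in\F_{n+1}$ is unramified at all finite places and has trivial central character. By Cauchy's identity,
\begin{equation}\label{eq:twistsum}
\sum_{l\le N}\Big|\sum_{\pi\in\mS}b_\pi\lambda_{\pi\times\pi_0}(l)\Big|^2
\end{equation}
is a continuous function of the Satake parameters of $\pi_0$ at the primes up to $N$. Replace these parameters by independent Haar random elements of $\mathrm{SU}(n+1)$. The Schur polynomials with at most $n$ parts are orthonormal on this group. So the mean of \eqref{eq:twistsum} is $\sum b_\pi\bar{b_{\pi'}}G^\flat(N)_{\pi,\pi'}$, which equals $\|G^\flat(N)\|$ for a suitable unit vector $b$. Some choice of tempered parameters attains at least this mean.

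At any finite set of primes, the Satake parameters of Hecke--Maass cusp forms for $\mathrm{SL}_{n+1}(\Z)$ are equidistributed for the Plancherel measure \cite{MT}. In particular, they come arbitrarily close to any tempered choice. We can therefore choose $\pi_0$ so that \eqref{eq:twistsum} is at least $\frac12\|G^\flat(N)\|$, and $\lambda_{\pi_0\times\tilde\pi_0}(l)\ll l^\eps$ for $l\le N$. By duality, $C(N,\mS,\pi_0)\gg N^{-\eps}\Delta_\mS(N)$. Combine this with \eqref{eq:lower}, and let $\eps\to0$ slowly as $p\to\infty$. \qed

\end{document}
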